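\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\theoremstyle{plain}
\newtheorem*{unnumberedpro}{Proposition}
\newcommand{\rn}{\mathbb{R}^{n+1}}
\newcommand{\E}{\mathcal{E}}

\title{An entropy formula relating volume collapse to scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In \cite{E}, Ecker studied bounded regions $(\Omega_t)_{t\in[0,T)}$ in $\rn$ whose smooth boundaries $M_t$ move by mean curvature. Following Perelman \cite{P}, he introduced the functional
\[
\mathcal W_H(\Omega,f,\tau)=\int_\Omega\big(\tau|\nabla f|^2+f-(n+1)\big)u\,dx+2\tau\int_{\partial\Omega}Hu\,dS,
\]
where $u=(4\pi\tau)^{-(n+1)/2}e^{-f}$, and conjectured that it is monotone when $H>0$. His purpose was to obtain a no local collapsing theorem, that is, a bound
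\begin{equation}\label{nc}
V(\Omega_t\cap B_r(x_0))\ge\kappa\,r^{n+1}
\end{equation}
for balls of radius $r\le\sqrt T$ which satisfy
\begin{equation}\label{adm}
V(\Omega_t\cap B_{r/2}(x_0))>0,\qquad
r^2\int_{M_t\cap B_r(x_0)}|H|\,dS\le c_1V(\Omega_t\cap B_{r/2}(x_0)),
\end{equation}
together with a doubling condition that we shall not need. Such a bound prevents the grim reaper, the catenoid and a pair of parallel hyperplanes from arising as rescaling limits.

The conjectured inequality was recently disproved by Chen and Wang \cite{CW}. The question of collapse, which is closely tied to Ilmanen's multiplicity one conjecture \cite{I}, has been answered by other methods in several cases. For curves this is due to Huisken \cite{Hu2}. For $H>0$ it is due to White \cite{Wh2}, Sheng and Wang \cite{ShW} and Andrews \cite{An}, with a local version by Brendle and Naff \cite{BN}. Bamler and Kleiner \cite{BK} proved the multiplicity one conjecture for surfaces in $\mathbb R^3$, and Sun, Wang and Xue \cite{SWX} gave a second proof for tangent flows at the first singular time. Both proofs use the Gauss--Bonnet theorem. For $n\ge3$ and no sign condition on $H$, Han and Wang \cite{HW} showed that tangent flows have multiplicity one if $\int_{M_t}|A|^n\,dS$ stays bounded, a hypothesis which forces the tangent flows at singular points to be compact.

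In this paper we construct a different entropy which detects collapse, and we estimate its rate of change along every compact embedded solution, in every dimension. For $x\in M$ let
\begin{equation}\label{sigma}
\sigma(x)=\sup_{y\in M\setminus\{x\}}Z(x,y),\qquad
Z(x,y)=\frac{2\,|(x-y)\cdot\nu(x)|}{|x-y|^2+\big((x-y)\cdot\nu(x)\big)^2}.
\end{equation}
On two parallel hyperplanes, $1/\sigma$ is the distance between them. Fix constants $\gamma\ge1$ and $K\ge0$. For $x_0\in\rn$ and $\tau>0$ put
\[
\rho=\frac{e^{-|x-x_0|^2/4\tau}}{(4\pi\tau)^{n/2}},\qquad
k^2=36\Big(\gamma\,\frac{|x-x_0|^2}{2\tau^2}+\frac{\gamma n}{\tau}+K^2\Big),
\]
and define
\begin{equation}\label{ent}
\E(M,x_0,\tau)=\int_M\Big(\log_+\frac{\sigma^2}{k^2}+37\gamma\Big)\rho\,dS .
\end{equation}
We prove that, if $\partial\tau/\partial t=-1$, then in the integrated sense
\begin{equation}\label{formula}
\begin{split}
\frac d{dt}\E(M_t,x_0,\tau)\le&-\gamma\int_{M_t}\Big(H-\frac{(x-x_0)\cdot\nu}{2\tau}\Big)^2\rho\,dS\\
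&+18\int_{M_t}\Big(|A|^2-\gamma H^2-\frac{\gamma n}\tau-K^2\Big)_+\rho\,dS .
\end{split}
\end{equation}

For $\gamma=1$ and $K=0$, the last integrand is the negative part of $R+n/\tau$, where $R=H^2-|A|^2$ is the scalar curvature of $M_t$. Thus negative scalar curvature is the only obstruction to monotonicity. With $K=0$ and a suitable $\gamma$, the entropy is scaling invariant and monotone along every mean convex solution, and it is constant exactly on homothetically shrinking ones. These are the properties sought in \cite{E}.

The formula has two main consequences, neither of which involves the sign of $H$. The first holds without any curvature assumption (Theorem \ref{thm:volume}):

\medskip\noindent
{\sl No compact embedded solution collapses below the scale of its negative scalar curvature. In balls satisfying \eqref{adm},
\[
V(\Omega_t\cap B_r(x_0))\ge\kappa\,r^n\min\Big\{r,\ \big(\sup_{M_0}\sigma\big)^{-1},\ \big(\sup_{s\le t}\sup_{M_s}R_-\big)^{-1/2}\Big\},
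\]
where $\kappa>0$ depends only on $n$, $c_1$ and the area ratios of $M_0$.}

\medskip\noindent
In particular, the grim reaper is never the only singularity model of an embedded solution at the scale of its maximal curvature. For immersed curves it can be \cite{A}. The second consequence is the following (Corollary \ref{cor:main}):

\medskip\noindent
{\sl Suppose that $R\ge-C\big(H^2+\frac1{T-t}\big)$ for some constant $C$. Then \eqref{nc} holds for all $t<T$ in all balls of radius $r\le\sqrt T$ which satisfy \eqref{adm}, and every limit flow has multiplicity one.}

\medskip\noindent
No upper curvature bound is assumed here, and limits with moving centres are included. It is enough to have a scaling invariant $L^p$ bound for $R_-$ with some $p>1$. For $n\ge3$ one such bound is $\sup_t\int_{M_t}R_-^{n/2}\,dS<\infty$, which is implied by the hypothesis of \cite{HW}.

We do not prove the multiplicity one conjecture for $n\ge3$ without a hypothesis. We do show that our integral condition is necessary and sufficient for the absence of multiple hyperplanes and of junctions of half-hyperplanes among the limit flows (Theorem \ref{thm:equiv}). This strong form of the conjecture is therefore equivalent to a one-sided estimate for an intrinsic quantity. For surfaces, the Gauss--Bonnet theorem supplies that estimate only with $p=1$, so we do not recover \cite{BK}.

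Our calculation uses the two-point method of \cite{Hu2} and \cite{An}. For the reciprocal $\mu$ of the radius of the largest pair of tangent balls, Brendle's computation \cite{B} leads to $(\partial_t-\Delta)\log\mu\le|A|^2$. In general this inequality produces an error at every scale. The new step is to replace the balls by the ellipsoids implicit in \eqref{sigma}. Then the source term vanishes wherever $|A|\le\sigma/6$, and under the hypothesis above, what remains of it is absorbed by the dissipation in Huisken's monotonicity formula \cite{Hu1}. The idea of integrating the logarithm of a separation function against a backward heat kernel comes from \cite{BK}. A version with tangent balls appears in \cite{HW}.

Section 2 derives the geometric consequences of an upper bound for $\E$. Section 3 proves the entropy formula, and Section 4 applies it to collapse and to rescaling limits. Appendix A shows that Ecker's own entropy is bounded from below along mean convex solutions. Appendix B contains the proof of the evolution inequality for $\sigma$.

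\section{An entropy functional for embedded hypersurfaces}

Let $\Omega\subset\rn$ be a bounded open set with smooth boundary $M$, not necessarily connected. We write $\nu$ for the outer unit normal, $A=d\nu$, $H=\operatorname{tr}A$, and $|M\cap B|$ for area. The Colding--Minicozzi entropy $\Lambda(M)=\sup_{x_0,\tau}\int_M\rho\,dS$ is finite, and
\begin{equation}\label{area}
|M\cap B_r(x_0)|\le c(n)\Lambda(M)\,r^n .
\end{equation}
The inequality $\sigma(x)\le a$ says that $M$ avoids two open ellipsoids which touch it at $x$ from opposite sides. Their semi-axes are $1/(2a)$ in the normal direction and $1/(\sqrt2a)$ in the tangential directions.

\begin{pro}\label{pro:basic}
\begin{enumerate}
\item The function $\sigma$ is positive and continuous, and it is jointly continuous in smooth families. It bounds the absolute values of the principal curvatures. At each point it either equals the largest of these, or the supremum in \eqref{sigma} is attained.
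\item On $G_L=\{\sigma\le L\}$ we have $|\nu(x)-\nu(y)|\le2L|x-y|$.
\item The map $(x,s)\mapsto x-s\nu(x)$ sends $G_L\times(0,\frac1{4L})$ injectively into $\Omega$, with Jacobian at least $(3/4)^n$. The same holds for $x+s\nu(x)$ and $\rn\setminus\bar\Omega$.
\end{enumerate}
\end{pro}

\noindent{\bf Proof.} (1) Since $M$ lies in no hyperplane, $\sigma>0$. If $x_j,y_j\to x$ and $(y_j-x_j)/|y_j-x_j|\to v$, then $Z(x_j,y_j)\to|A(v,v)|$ by Taylor's formula. This remains true in smooth families. Together with the compactness of $M$, it gives upper semicontinuity and the last two assertions. Lower semicontinuity holds because $\sigma$ is a supremum of continuous functions.

(2) Let $d=1/(2L)$. For $x\in G_L$ and $y\in M$ we have $|(x-y)\cdot\nu(x)|\le L|x-y|^2$. Hence $B_d(x-d\nu(x))\subset\Omega$ and $B_d(x+d\nu(x))\subset\rn\setminus\bar\Omega$. For $x,y\in G_L$ it follows that
\[
|x-y\pm d(\nu(x)+\nu(y))|^2\ge4d^2 .
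\]
Adding the two inequalities gives $|x-y|^2\ge d^2|\nu(x)-\nu(y)|^2$.

(3) Because of these balls, $x$ is the unique point of $M$ nearest to $x\mp s\nu(x)$. The Jacobian is $\det(I\mp sA)$. \qed

\medskip
On $B_r(x_0)$ and for $\tau=r^2$ we have $\rho\ge r^{-n}/c(n)$ and $k^2\le c(n)\gamma\ell^{-2}$, where $\ell=\min\{r,1/K\}$. Therefore
\begin{equation}\label{log}
\int_{M\cap B_r(x_0)}\big(1+\log_+(\ell\sigma)\big)\,dS\le c(n)\,\E(M,x_0,r^2)\,r^n .
\end{equation}
The next two propositions show what a bound for the left hand side implies.

\begin{pro}\label{pro:volume}
Let $0<\ell\le r$. Suppose that $B_r(x_0)$ satisfies \eqref{adm} for $\Omega$ and that
\[
\int_{M\cap B_r(x_0)}\big(1+\log_+(\ell\sigma)\big)\,dS\le c_2r^n .
\]
Then $V(\Omega\cap B_r(x_0))\ge\kappa r^n\ell$ with $\kappa=\kappa(n,c_1,c_2)>0$. The same is true with $\Omega$ replaced throughout by $\rn\setminus\bar\Omega$.
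\end{pro}

\noindent{\bf Proof.} We may take $r=1$ and $x_0=0$. Let $v=V(\Omega\cap B_{1/2})$ and $m(s)=|M\cap B_s|$. We may assume that $v$ is smaller than any chosen constant depending on $n$ and $c_1$. The relative isoperimetric inequality in $B_{1/2}$ then gives $m(1/2)\ge v^{n/(n+1)}/c(n)>0$. By the Michael--Simon inequality \cite{MS} and \eqref{adm},
\[
m(s)^{\frac{n-1}n}\le c(n)\big(m'(s)+c_1v\big)
\]
for almost every $s\in(1/2,1)$. For $n=1$ this holds because $M$ either meets $\partial B_s$ or has a closed component in $B_s$. The left hand side is at least $v^{(n-1)/(n+1)}/c(n)$, so for small $v$ it absorbs the last term. Integration yields $m(3/4)\ge\delta=\delta(n)>0$.

Let $L=e^{2c_2/\delta}/\ell$. The set $\{\sigma>L\}\cap B_1$ has area at most $\delta/2$, so $|G_L\cap B_{3/4}|\ge\delta/2$. Since $L\ge1$, Proposition \ref{pro:basic}(3) gives
\[
V(\Omega\cap B_1)\ge\Big(\frac34\Big)^n\frac\delta8\,e^{-2c_2/\delta}\,\ell .
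\]
The argument for the complement is identical. \qed

\begin{pro}\label{pro:mult}
Let $M_j=\partial\Omega_j$, and suppose that
\[
\sup_j\int_{M_j\cap B}(1+\log_+\sigma)\,dS<\infty
\]
for every ball $B$. Then a subsequence of $(\Omega_j)$ converges in $L^1_{loc}$ to a set $\Omega'$ of locally finite perimeter, and along it the area measures of $M_j$ converge to $\mathcal H^n\llcorner\partial^*\Omega'$. In particular, the limit has multiplicity one.
\end{pro}

\noindent{\bf Proof.} The set $\Omega'$ exists by compactness in $BV$. Let $0\le\zeta\in C^1_c(\rn)$. Since perimeter is lower semicontinuous, we only have to bound $\limsup\int_{M_j}\zeta\,dS$ from above. Pass to a subsequence which realises this upper limit.

Fix $L>1$. By Proposition \ref{pro:basic}(2) and Kirszbraun's theorem, the normal of $M_j$ on $\{\sigma\le L\}$ extends to a $2L$-Lipschitz vector field $X_j$ on $\rn$ with $|X_j|\le1$. Hence
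\[
\int_{M_j}\zeta\,dS\le\int_{M_j}\zeta X_j\cdot\nu\,dS+2\int_{\{\sigma>L\}}\zeta\,dS
\le\int_{\Omega_j}\operatorname{div}(\zeta X_j)\,dx+\frac c{\log L},
\]
with $c$ independent of $j$ and $L$. Along a further subsequence, $X_j\to X$ locally uniformly and $DX_j\to DX$ weakly$^*$ in $L^\infty$. The last integral then tends to
\[
\int_{\Omega'}\operatorname{div}(\zeta X)\,dx\le\int_{\partial^*\Omega'}\zeta\,d\mathcal H^n .
\]
Now let $L\to\infty$. \qed

\section{An entropy formula for mean curvature flow}

From now on $M_t=\partial\Omega_t$, $t\in[0,T)$, is a smooth, compact, embedded solution of $\partial x/\partial t=-H\nu$. We write $\Box=\partial_t-\Delta$ for the heat operator of $M_t$. Recall that
\[
\Box x=0,\qquad\Box\nu=|A|^2\nu,\qquad\Box A^i_j=|A|^2A^i_j .
\]
For $\tau=t_0-t>0$ put $\phi=H-(x-x_0)\cdot\nu/2\tau$. Huisken's formula \cite{Hu1}, with a smooth weight $w$, reads
\begin{equation}\label{huisken}
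\frac d{dt}\int_{M_t}w\rho\,dS=\int_{M_t}(\Box w-w\phi^2)\rho\,dS .
\end{equation}
In particular $\Lambda(M_t)\le\Lambda(M_0)$.

\begin{pro}\label{pro:evol}
The inequality
\[
\Box\log\sigma\le9\Big(|A|^2-\frac{\sigma^2}{36}\Big)_+
\]
holds in the barrier sense. That is, near each point $(x,t)$ with $t>0$ there is a smooth function $\psi\le\log\sigma$ which agrees with $\log\sigma$ at $(x,t)$ and satisfies $\Box\psi\le9(|A|^2-\sigma^2/36)_+$ there.
\end{pro}

The proof is given in Appendix B.

\begin{theo}\label{thm:formula}
Let $\gamma\ge1$, $K\ge0$, $x_0\in\rn$ and $\tau=t_0-t$, and set
\[
D=\big(|A|^2-\gamma H^2-\gamma n/\tau-K^2\big)_+ .
\]
Then for $0\le t_1<t_2<\min\{t_0,T\}$,
\[
\E(M_{t_2},x_0,t_0-t_2)-\E(M_{t_1},x_0,t_0-t_1)\le\int_{t_1}^{t_2}\!\!\int_{M_t}\big(18D-\gamma\phi^2\big)\rho\,dS\,dt .
\]
\end{theo}

\noindent{\bf Proof.} Since $\Box|x-x_0|^2=-2n$, we have $\Box k^2=36\gamma|x-x_0|^2/\tau^3\ge0$. The logarithm is increasing and concave, so
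\begin{equation}\label{k1}
\Box\log k^2\ge0 .
\end{equation}
From $H^2\le2\phi^2+|x-x_0|^2/2\tau^2$ we also get
\begin{equation}\label{k2}
18\Big(|A|^2-\frac{k^2}{36}\Big)_+\le 18D+36\gamma\phi^2=:G .
\end{equation}

The functions $G$ and $U=\log_+(\sigma^2/k^2)$ are continuous and nonnegative. Given $\epsilon>0$, choose smooth functions $w_1$ on $M_{t_1}$ and $\tilde G$ on the flow over $[t_1,t_2]$ with
\[
U(\cdot,t_1)<w_1<U(\cdot,t_1)+\epsilon,\qquad G<\tilde G<G+\epsilon .
\]
Let $w$ solve $\Box w=\tilde G$ with $w(\cdot,t_1)=w_1$. Then $w>0$.

We claim that $U<w$. If not, there is a first time $t>t_1$ and a point $x$ at which $U=w$. There $U>0$, so $\sigma>k$. Let $\psi$ be the barrier of Proposition \ref{pro:evol}. The smooth function $2\psi-\log k^2-w$ is nonpositive near $(x,t)$ up to time $t$, and it vanishes at $(x,t)$. Hence at that point
\[
0\le\Box(2\psi-\log k^2-w)\le G-\tilde G<0
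\]
by \eqref{k1} and \eqref{k2}. This contradiction proves the claim.

Integrating \eqref{huisken} and letting $\epsilon\to0$, we obtain
\[
\int_{M_{t_2}}U\rho\,dS-\int_{M_{t_1}}U\rho\,dS\le\int_{t_1}^{t_2}\!\!\int_{M_t}\big(18D+36\gamma\phi^2\big)\rho\,dS\,dt .
\]
Adding the integral of \eqref{huisken} for the constant weight $37\gamma$ completes the proof. \qed

\begin{cor}
Suppose that $|A|^2\le\gamma H^2$ along the flow, and take $K=0$. Then $\E(M_t,x_0,t_0-t)$ is nonincreasing. It is constant if and only if $M_t$ shrinks homothetically to $(x_0,t_0)$.
\end{cor}

\noindent{\bf Proof.} Here $D=0$. If $\E$ is constant, then $\phi=0$. The converse holds because $\E$ is scaling invariant when $K=0$. \qed

\begin{rem}
The hypothesis holds for every curve, with $\gamma=1$. It also holds for every mean convex solution, with $\gamma=\max\{1,\sup_{M_0}|A|^2/H^2\}$, by the maximum principle \cite{HS}.
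\end{rem}

\section{No local collapsing and its consequences}

For $\gamma\ge1$ let
\[
K_\gamma(t)=\max\Big\{\sup_{M_0}\sigma,\ \sup_{s\le t}\sup_{M_s}\big(|A|^2-\gamma H^2\big)_+^{1/2}\Big\}.
\]

\begin{theo}\label{thm:volume}
There is a constant $\kappa=\kappa(n,\gamma,c_1,\Lambda(M_0))>0$ such that
\[
V(\Omega_t\cap B_r(x_0))\ge\kappa\,r^n\min\{r,1/K_\gamma(t)\}
\]
for all $t\in[0,T)$ and all balls satisfying \eqref{adm}. The same holds for $\rn\setminus\bar\Omega_t$.
\end{theo}

\noindent{\bf Proof.} Fix $t$ and $r$, and take $K=K_\gamma(t)$ and $t_0=t+r^2$. Then $D=0$ up to time $t$, and $\sigma\le k$ on $M_0$. By Theorem \ref{thm:formula},
\[
\E(M_t,x_0,r^2)\le\E(M_0,x_0,t+r^2)\le37\gamma\Lambda(M_0).
\]
Now apply \eqref{log} and Proposition \ref{pro:volume}. \qed

\medskip
For $\lambda_j\to0$, $x_j\in\rn$ and $t_j\to T$ with $t_j\le T$, consider the rescaled flows
\[
\Omega^j_s=\lambda_j^{-1}\big(\Omega_{t_j+\lambda_j^2s}-x_j\big),\qquad M^j_s=\partial\Omega^j_s .
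\]

\begin{defi}
As in \cite{E}, a \emph{rescaling limit} is a smooth limit $(\Omega'_s)$ of these regions. A \emph{limit flow} is a nonzero limit of $(M^j_s)_{s<0}$ in the sense of Brakke flows. We call a smooth region \emph{noncollapsed} if for each $c_1$ there is a $\kappa>0$ such that \eqref{adm} implies \eqref{nc} in balls of every radius, both for the region and for its complement.
\end{defi}

Tangent flows at time $T$ are limit flows. By a diagonal argument, so are blow-ups of limit flows. The regions bounded by two parallel hyperplanes, by the grim reaper hypersurface, and by the catenoid in $\mathbb R^3$ (or its product with $\mathbb R^{n-2}$) all fail to be noncollapsed; see \cite[Section 2]{E}.

\begin{cor}\label{cor:models}
Let $(\Omega'_s)$ be a rescaling limit with $t_j<T$ and $\lambda_jK_\gamma(t_j)\to0$ for some $\gamma$. Then $\Omega'_s$ is noncollapsed for all $s\le0$.
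\end{cor}

\noindent{\bf Proof.} Suppose that a ball satisfies \eqref{adm} in the limit. Then every slightly smaller concentric ball satisfies \eqref{adm} for $\Omega^j_s$, with constant $2c_1$, once $j$ is large. Apply Theorem \ref{thm:volume} and pass to the limit. \qed

\begin{rem}
Let $Q(t)=\sup_{s\le t}\sup_{M_s}|A|$, and suppose that the grim reaper is a rescaling limit with $\lambda_j=1/Q(t_j)$. By the corollary with $\gamma=1$, there are a constant $c>0$ and points at times $s_j\le t_j$ where $R\le-c\,Q(t_j)^2$. Rescaling by $Q(s_j)$ about these points gives a complete limit of bounded curvature whose scalar curvature is negative somewhere. The grim reaper is intrinsically flat, so it is never the only singularity model at the scale of maximal curvature.
\end{rem}

We now turn to an integral condition which controls all limits.

\begin{theo}\label{thm:equiv}
The following statements are equivalent.
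\begin{enumerate}
\item[(a)] There are $\gamma\ge1$, $p>1$ and $c_3$ such that
\[
\int_{(t-r^2)_+}^t\int_{M_s\cap B_r(x_0)}\big(|A|^2-\gamma H^2\big)_+^p\,dS\,ds\le c_3r^{n+2-2p}
\]
for all $x_0\in\rn$, $t\in[0,T)$ and $r\le\sqrt{T-t}$.
\item[(b)] Every limit flow which is a static cone, invariant under $n-1$ independent translations, is a hyperplane of multiplicity one.
\item[(c)] For every $q\in(0,1)$ there is a constant $c_4$ such that
\[
\int_{M_t\cap B_r(x_0)}\sigma^q\,dS+\int_{(t-r^2)_+}^t\int_{M_s\cap B_r(x_0)}\sigma^{2+q}\,dS\,ds\le c_4r^{n-q}
\]
for all $x_0\in\rn$, $t\in[0,T)$ and $r\le\sqrt T$.
\end{enumerate}
If they hold, then {\rm(a)} holds with $\gamma=1$, that is, for $R_-$.
\end{theo}

The entropy formula enters in the step from (a) to (b). The step from (b) to (c) follows Cheeger, Haslhofer and Naber \cite{CHN}. We shall use White's regularity theorem \cite{Wh3} in the following form: if smooth flows converge in a backward parabolic ball to a smooth flow of multiplicity one, then they converge smoothly in smaller balls, up to the final time.

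\medskip
\noindent{\bf Proof of Theorem \ref{thm:equiv}.} Constants $c$ in this proof may depend on the flow. Since $|A|^2\le n\sigma^2$, (c) implies (a) with $\gamma=1$ and $p=1+q/2$.

\smallskip
\emph{(a) implies (b).} Let $r^2\le T-t$, and take $t_0=t+r^2$ and $K=1/r+\sup_{M_0}\sigma$. Then
\[
D\le r^{2p-2}\big(|A|^2-\gamma H^2\big)_+^p .
\]
Divide $[0,t]$ into the intervals on which $\tau_i\le\tau\le2\tau_i$, where $\tau_i=2^ir^2$ and $i\ge0$. Since $t_0\le T$, condition (a) applies on the $i$-th interval to balls of radius $\sqrt{\tau_i}$. We cover $\rn$ by a lattice of such balls and use the decay of $\rho$ to find
\[
\int_0^t\!\int_{M_s}D\rho\,dS\,ds\le c\,r^{2p-2}\sum_{i\ge0}\tau_i^{1-p}\le c .
\]
Theorem \ref{thm:formula} gives $\E(M_t,x_0,r^2)\le c$. As $rK\le c$, inequality \eqref{log} yields
\[
\int_{M_t\cap B_r(x_0)}\big(1+\log_+(r\sigma)\big)\,dS\le c\,r^n\qquad\text{for }r^2\le T-t .
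\]
After rescaling, this applies to $M^j_s$ in all balls of radius $\sqrt{-s}$. By Proposition \ref{pro:mult}, every limit flow has multiplicity one.

A cone as in (b) therefore has the form $C_0\times\mathbb R^{n-1}$, where $C_0\subset\mathbb R^2$ is a stationary union of finitely many distinct rays of multiplicity one. If it is not a hyperplane, there are at least three rays. Suppose that this is so. The convergence is smooth away from $\{0\}\times\mathbb R^{n-1}$.

For $\zeta\in C^1_c(\rn)$ we have
\[
\frac d{ds}\int_{M^j_s}\zeta^2\,dS\le\int_{M^j_s}\Big(2|D\zeta|^2-\frac12H^2\zeta^2\Big)dS .
\]
Together with \eqref{area} and (a), this bounds $\int_{-2}^{-1}\int_{M^j_s\cap B_2}|A|^2\,dS\,ds$ independently of $j$. Choose $s_j\in[-2,-1]$ such that $\Sigma_j=M^j_{s_j}$ satisfies $\int_{\Sigma_j\cap B_2}|A|^2\,dS\le c$.

Let $P\subset\mathbb R^2$ be the closed disc of small radius $\epsilon$ about the origin. By \eqref{area}, the part of $\Sigma_j$ in $P\times B_1^{n-1}$ has area at most $c\epsilon$. The integral of $|A|$ over this part is thus at most $c\sqrt\epsilon$. By the coarea formula and Sard's theorem, there is a $y_j\in B_1^{n-1}$ such that $\Gamma_j=\Sigma_j\cap(P\times\{y_j\})$ is an embedded one-dimensional manifold with
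\[
\int_{\Gamma_j}|A|\,d\mathcal H^1\le c\sqrt\epsilon .
\]

For large $j$, the boundary of $\Gamma_j$ consists of one point near each ray, and $\nu$ is almost orthogonal to that ray and to $\mathbb R^{n-1}$ there. Along an arc of $\Gamma_j$, the normal $\nu$ changes by at most $c\sqrt\epsilon$. If $\epsilon$ is small, each arc must therefore join two opposite rays. There are at least two arcs, and their end points alternate on $\partial P$. Hence they intersect, which contradicts embeddedness.

\smallskip
\emph{(b) implies (c).} First let $n\ge2$, and consider a limit flow which is a static cone $C_0\times\mathbb R^{n-2}$. By (b), its tangent cones away from the axis are hyperplanes of multiplicity one. By Allard's theorem, the link of $C_0$ consists of disjoint great circles of $S^2$ with multiplicity one. There can be only one, so the cone is again a hyperplane of multiplicity one.

Call a Brakke flow \emph{$n$-selfsimilar} if it is homothetically shrinking for negative times, and is either invariant under $n$ independent spatial translations, or static and invariant under at least $n-2$ of them. We have shown that such a flow can agree with a limit flow for negative times only if it is then a hyperplane of multiplicity one.

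Closeness of flows will refer to the pseudometric of \cite{CHN}, which describes Brakke convergence in the unit parabolic ball. We use the following case of the quantitative stratification theorem proved there.

\smallskip\noindent
{\sl Let $\eta,\epsilon>0$ and $0<\theta<1$, and consider a Brakke flow in the parabolic ball of radius $2$. The points of the unit parabolic ball at which none of the blow-ups at scales $\lambda\in[\theta,1]$ is $\eta$-close to an $n$-selfsimilar flow can be covered by $c\,\theta^{1-n-\epsilon}$ parabolic balls of radius $\theta$. Here $c$ depends only on $n$, $\eta$, $\epsilon$ and a mass bound.}

\smallskip
We apply this to our flow stopped at some time before $T$ and continued by the zero measure. We claim that there is an $\eta>0$, independent of the stopping time, with the following property. If the blow-up at a point $(x,t)$ of the flow, at a scale $\lambda\le\eta$, is $\eta$-close to an $n$-selfsimilar flow, then $\sigma(x,t)\le5/\lambda$.

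Otherwise there are counterexamples $(x_j,t_j,\lambda_j)$ with $\eta_j\to0$. Then $\sigma(x_j,t_j)\to\infty$, so $t_j\to T$. A subsequence converges to a limit flow of Gaussian density at least one at the origin, which agrees with an $n$-selfsimilar flow in the backward unit ball. Blowing up once more at the origin shows that this selfsimilar flow is itself a limit flow, hence a hyperplane of multiplicity one. By White's theorem, $M^j_0$ converges smoothly to this hyperplane in $B_{3/4}$. Thus $Z(0,y)\to0$ uniformly for $|y|\le1/2$, while $Z(0,y)\le2/|y|\le4$ for $|y|\ge1/2$. This contradicts $\lambda_j\sigma(x_j,t_j)>5$ and proves the claim.

Now let $t\ge T/2$ and $r\le\min\{\eta,\sqrt{T/8}\}$. Stop the flow at time $t$ and rescale it by $r$ about $(x_0,t)$. It follows that the set $\{\sigma>5/(\theta r)\}$ in $B_r(x_0)\times(t-r^2,t]$ is covered by $c\,\theta^{1-n-\epsilon}$ parabolic balls of radius $\theta r$. By \eqref{area}, its slice at time $t$ has area at most $c\,\theta^{1-\epsilon}r^n$, and its space-time measure is at most $c\,\theta^{3-\epsilon}r^{n+2}$. Taking $\epsilon<1-q$ and summing over $\theta=2^{-i}$ gives (c) in this range. For $t\le T/2$ the function $\sigma$ is bounded, and larger radii follow by covering. \qed

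\begin{cor}\label{cor:main}
Suppose that {\rm(a)} holds. This is the case if
\[
R\ge-C\Big(H^2+\frac1{T-t}\Big)
\]
for some constant $C$, or if $n\ge3$ and $\sup_{t<T}\int_{M_t}R_-^{n/2}\,dS<\infty$. Then:
\begin{enumerate}
\item For each $c_1$ there is a $\kappa>0$ such that \eqref{nc} holds for all $t\in[0,T)$ in all balls of radius $r\le\sqrt T$ which satisfy \eqref{adm}. The same holds for $\rn\setminus\bar\Omega_t$.
\item Every rescaling limit is noncollapsed. In particular, the grim reaper, the catenoid and a pair of parallel hyperplanes do not occur.
\item Every time slice of every limit flow is the reduced boundary of a set of locally finite perimeter, with multiplicity one.
\item The time $-1$ slice of every tangent flow is smooth outside a closed set of Hausdorff dimension at most $n-3$.
\end{enumerate}
\end{cor}

\noindent{\bf Proof.} The first condition gives (a) with $\gamma=C+1$ and any $p>1$, by \eqref{area}. The second gives (a) with $\gamma=1$ and $p=n/2$.

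By (c) and \eqref{area}, the hypothesis of Proposition \ref{pro:volume} holds with $\ell=r$ for all $r\le\sqrt T$. This proves (1), and (2) follows as in Corollary \ref{cor:models}. Proposition \ref{pro:mult} gives (3). Tangent cones of the slice in (4) are static limit flows. Those with at least $n-2$ independent translation symmetries are hyperplanes of multiplicity one. So (4) follows from Allard's theorem and dimension reduction \cite{Wh1}. \qed

\medskip
As a further application, curvature pinching alone forces the singularities known from the mean convex case.

\begin{cor}
If $|A|^2\le\gamma H^2+K^2$ along the flow, then every tangent flow at a singular point is a round shrinking sphere or cylinder of multiplicity one.
\end{cor}

\noindent{\bf Proof.} Corollary \ref{cor:main} applies. Let $\Sigma$ be the time $-1$ slice. The convergence is smooth on its regular part, so $|A|^2\le\gamma H^2$ and $H=x\cdot\nu/2$ there. In particular $|A|$ is locally bounded, and all iterated tangent cones of $\Sigma$ have flat regular part.

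If $\Sigma$ had a singular point, dimension reduction would produce an iterated tangent cone $C_0\times\mathbb R^{n-m}$, where $m\ge3$ and $C_0$ has an isolated singularity. The link of $C_0$ would consist of disjoint equators, hence of a single one, which is a contradiction. So $\Sigma$ is smooth.

Differentiating $H=x\cdot\nu/2$ gives $|\nabla H|\le\sqrt\gamma\,|x||H|/2$. On each component, $H$ therefore vanishes everywhere or nowhere. A smooth complete embedded shrinker with polynomial area growth and $H\ge0$ is a hyperplane, a round sphere or a round cylinder \cite{Hu1,CM}. Any two of these intersect, so $\Sigma$ is connected. White's theorem excludes the hyperplane at a singular point. \qed

\section*{Appendix A. A logarithmic Sobolev inequality for the enclosed region}

Let $\mu_H(\Omega,\tau)$ be the infimum of $\mathcal W_H(\Omega,f,\tau)$ under the constraint $\int_\Omega u\,dx=1$. The conjecture in \cite{E} was meant to bound $\mu_H$ from below along the flow. For mean convex solutions, Andrews \cite{An} proved that interior and exterior tangent balls of radius $\alpha/H$ persist. Then $H\ge\alpha\sigma$ for all time, and the following proposition gives the desired bound.

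\begin{unnumberedpro}
If $H\ge\alpha\sigma$ on $M$ with $0<\alpha\le1$, then for all $\tau>0$
\[
\mu_H(\Omega,\tau)\ge(n+1)\log\alpha-c(n).
\]
\end{unnumberedpro}

\noindent{\bf Proof.} By scaling we may take $\tau=1$. Write $u=\varphi^2$ and
\[
F=4\int_\Omega|\nabla\varphi|^2\,dx+2\int_MHu\,dS,
\]
so that $\mathcal W_H=F-\int_\Omega u\log u\,dx-c(n)$. On $\{\sigma\le1\}$ we integrate along the segments of Proposition \ref{pro:basic}(3). On $\{\sigma>1\}$ we use $H\ge\alpha$. This gives
\[
\int_Mu\,dS\le c(n)\int_\Omega(u+|\nabla u|)\,dx+\frac1\alpha\int_MHu\,dS .
\]
Also $\int_\Omega|\nabla u|\,dx\le1+F$. The Sobolev inequality in $\rn$, applied to the extension of $u$ by zero, now yields $\|u\|_{(n+1)/n}\le c(n)(1+F)/\alpha$. By Jensen's inequality,
\[
\int_\Omega u\log u\,dx\le(n+1)\log\|u\|_{\frac{n+1}n}\le F-(n+1)\log\alpha+c(n),
\]
and the claim follows. \qed

\section*{Appendix B. Proof of the evolution inequality for $\sigma$}

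We prove Proposition \ref{pro:evol} at a point $(x,t)$. By scaling we may assume that $\sigma(x,t)=1$. Then $|Av|\le|v|$ at this point. We need a barrier with
\begin{equation}\label{goal}
\Box\psi\le\big(9|A|^2-\tfrac14\big)_+ .
\end{equation}
Neither the statement nor the evolution equations change if $\nu$ is replaced by $-\nu$. By Proposition \ref{pro:basic}(1) there are two cases.

\medskip
\emph{Case 1: the supremum is attained at some $y\ne x$.} Put
\[
z=x-y,\qquad h=z\cdot\nu(x),\qquad N=\tfrac12(|z|^2+h^2),
\]
and choose the sign of $\nu=\nu(x)$ so that $h>0$. Then $Z=h/N$, and $N=h$ at our pair of points. Choose an orthonormal basis $e_1,\dots,e_n$ of $T_xM_t$ with $z=se_1+h\nu$ and $s\ge0$. The equation $N=h$ says that
\[
s^2=2h(1-h),\qquad0<h\le1 .
\]
As a function of $y\in M_t$, the quantity $N-h$ has a minimum at the given point. Hence $se_1+(2h-1)\nu$ is normal to $T_yM_t$. Its length $m$ satisfies
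\[
m^2=1-s^2\in[\tfrac12,1].
\]
An orthonormal basis of $T_yM_t$ is therefore given by
\[
f_1=\frac{(2h-1)e_1-s\nu}m,\qquad f_i=e_i\quad(i\ge2).
\]

We now let $y$ depend on $x$, by identifying the normal coordinates at time $t$ defined by the bases $(e_i)$ and $(f_i)$. We keep this identification of parameter points fixed in time. Then $\psi=\log h-\log N$ is a smooth lower barrier for $\log\sigma$.

At the given point $\Box y=0$, since in these coordinates $\Delta y$ is the mean curvature vector at $y$. So $\Box z=0$. Moreover $\nabla_iz=0$ for $i\ge2$, and
\[
\nabla_1z=e_1-f_1=ae_1+b\nu,\qquad a=1-\frac{2h-1}m,\qquad b=\frac sm .
\]
Note that $|\nabla_1z|^2=2a$ and $z\cdot\nabla_1z=s+(1-h)b$. Using $\nabla_i\nu=Ae_i$ and $\Box\nu=|A|^2\nu$, we find
\begin{align*}
\nabla h&=be_1+sAe_1,&\Box h&=|A|^2h-2aA_{11},\\
\nabla N&=(s+b)e_1+hsAe_1,&\Box N&=-2a+h\,\Box h-|\nabla h|^2 .
\end{align*}
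Since $N=h$, this gives
\[
\Box\psi=\Big(\frac1h-1\Big)\Box h+\frac{2a+|\nabla h|^2}h+\frac{|\nabla h|^2-|\nabla N|^2}{h^2}.
\]

We sort the terms by their degree in $A$, using $s^2=2h(1-h)=1-m^2$. The quadratic terms are
\[
(1-h)|A|^2+2(1-h)\Big(\frac1h+1-h\Big)|Ae_1|^2 .
\]
The coefficient of $A_{11}$ in the linear term is
\[
-2a\frac{1-h}h+\frac{2bs}{h^2}-\frac{2s^2}h
=\frac{2(1-h)(1+2h)}h\Big(\frac1m-1\Big)
=\frac{4(1-h)^2(1+2h)}{m(1+m)} .
\]
The terms free of $A$ are
\begin{align*}
\frac{2a+b^2}h-\frac{s^2+2bs}{h^2}
&=-\frac{2(1-h)}h+\frac1h\Big(\frac1m-1\Big)^2\\
&=-\frac{2(1-h)}h+\frac{2(1-h)(1-m)}{m^2(1+m)} .
\end{align*}
Every term contains the factor $1-h$. This is the reason for the shape of the ellipsoids. We obtain $\Box\psi=(1-h)S$ with
\begin{align*}
S={}&|A|^2-\frac2h\big(1-|Ae_1|^2\big)+2(1-h)|Ae_1|^2\\
&+\frac{4(1-h)(1+2h)}{m(1+m)}A_{11}+\frac{2(1-m)}{m^2(1+m)} .
\end{align*}
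As $|Ae_1|\le1$ and $h\le1$, the second term is at most $-2+2|A|^2$. As $m\ge1/\sqrt2$ and $(1-h)(1+2h)\le9/8$, the coefficient of $A_{11}$ lies in $[0,4]$ and the last term is less than $3/4$. Hence
\[
S\le5|A|^2+4|A|-\tfrac54\le9|A|^2-\tfrac14 ,
\]
and \eqref{goal} follows because $0\le1-h\le1$.

\medskip
\emph{Case 2: some principal curvature has absolute value one.} Choose the sign of $\nu$ and an orthonormal basis so that $Ae_1=e_1$. Along the geodesic $y(s)$ from $x$ in the direction $e_1$,
\[
Z(x,y(s))=1+\tfrac s3\nabla_1A_{11}+O(s^2).
\]
Since $Z\le1$, we have $\nabla_1A_{11}=0$. So the vector $W=\frac12\sum_j(\nabla_jA_{11})e_j$ is orthogonal to $e_1$. Choose a local vector field $Y$, independent of time and of unit length at time $t$, such that at $x$
\[
Y=e_1,\qquad\nabla_1Y=W,\qquad\nabla_iY=0\quad(i\ge2).
\]
The function $\omega=A(Y,Y)/|Y|^2$ satisfies $\omega\le\sigma$. At $(x,t)$ we have $\omega=1$, $\nabla\omega=2W$ and $\partial_t\omega=\Delta A_{11}+|A|^2$. By the Codazzi equations and $\Delta Y\cdot Y=-|W|^2$,
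\begin{align*}
\Delta\omega&=\Delta A_{11}+4(\nabla_1A)(W,e_1)+2A(W,W)-2|W|^2\\
&\ge\Delta A_{11}+8|W|^2-4|W|^2=\Delta A_{11}+|\nabla\omega|^2 .
\end{align*}
Thus $\psi=\log\omega$ satisfies $\Box\psi=\Box\omega+|\nabla\omega|^2\le|A|^2$. Since $|A|\ge1$ in this case, \eqref{goal} follows. \qed

\begin{thebibliography}{SWX}

\bibitem[An]{An} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012), 1413--1418.

\bibitem[A]{A} S. Angenent, \emph{On the formation of singularities in the curve shortening flow}, J. Differential Geom. 33 (1991), 601--633.

\bibitem[BK]{BK} R. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem[B]{B} S. Brendle, \emph{A sharp bound for the inscribed radius under mean curvature flow}, Invent. Math. 202 (2015), 217--237.

\bibitem[BN]{BN} S. Brendle and K. Naff, \emph{A local noncollapsing estimate for mean curvature flow}, arXiv:2103.15641.

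\bibitem[CHN]{CHN} J. Cheeger, R. Haslhofer and A. Naber, \emph{Quantitative stratification and the regularity of mean curvature flow}, Geom. Funct. Anal. 23 (2013), 828--847.

\bibitem[CW]{CW} J. Chen and J. Wang, \emph{Counterexamples to Ecker's conjecture}, arXiv:2611.19837.

\bibitem[CM]{CM} T. H. Colding and W. P. Minicozzi II, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012), 755--833.

\bibitem[E]{E} K. Ecker, \emph{A formula relating entropy monotonicity to Harnack inequalities}, Comm. Anal. Geom. 15 (2007), 1025--1061.

\bibitem[HW]{HW} Y. Han and Z. Wang, \emph{Singularities of mean curvature flow with bounded total curvature II: multiplicity one}, arXiv:2611.29956.

\bibitem[Hu1]{Hu1} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.

\bibitem[Hu2]{Hu2} G. Huisken, \emph{A distance comparison principle for evolving curves}, Asian J. Math. 2 (1998), 127--133.

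\bibitem[HS]{HS} G. Huisken and C. Sinestrari, \emph{Mean curvature flow singularities for mean convex surfaces}, Calc. Var. Partial Differential Equations 8 (1999), 1--14.

\bibitem[I]{I} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, preprint (1995), arXiv:2601.21133.

\bibitem[MS]{MS} J. H. Michael and L. M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$}, Comm. Pure Appl. Math. 26 (1973), 361--379.

\bibitem[P]{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[ShW]{ShW} W. Sheng and X.-J. Wang, \emph{Singularity profile in the mean curvature flow}, Methods Appl. Anal. 16 (2009), 139--155.

\bibitem[SWX]{SWX} A. Sun, Z. Wang and J. Xue, \emph{Multiplicity one for mean curvature flow of surfaces at the first singular time}, arXiv:2612.16874.

\bibitem[Wh1]{Wh1} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997), 1--35.

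\bibitem[Wh2]{Wh2} B. White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003), 123--138.

\bibitem[Wh3]{Wh3} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005), 1487--1519.

\end{thebibliography}
\end{document}
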